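\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathscr N}
\newcommand{\TT}{\mathscr T}
\newcommand{\cS}{\mathcal S}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Two Weight Local $Tb$ Theorem]{Two Weight Inequalities for Riesz Transforms:\\ The Local $Tb$ Theorem with $L^2$ Test Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<d\le n$, and let $\sigma$ and $w$ be any two weights on $\R^n$ without a common point mass. We prove that the $d$-dimensional Riesz transform $\mathsf R_\sigma$ maps $L^2(\sigma)$ to $L^2(w)$ if and only if the classical $A_2$ condition holds, each cube $Q$ supports a function $b_Q$ with
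\[
\int_Q b_Q\,d\sigma=\sigma(Q),\qquad
\int_Q|b_Q|^2\,d\sigma+\int_Q|\mathsf R_\sigma b_Q|^2\,dw\lesssim\sigma(Q),
\]
and the same is true with the weights exchanged. There is no doubling, energy or geometric hypothesis, and the test functions need only be square integrable. The conditions are sufficient for every smooth singular kernel. The proof is deterministic, and proceeds by induction on the dimension of a space of polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\sigma$ and $w$ be weights on $\R^n$, that is, locally finite non-negative Borel measures, and let $0<d\le n$. The subject of this paper is the inequality
\begin{equation}\label{e:N}
\norm{\mathsf R_\sigma f}_{L^2(w)}\le\NN\norm f_{L^2(\sigma)},\qquad
\mathsf R_\sigma f(x)=\int\frac{x-y}{|x-y|^{d+1}}f(y)\,\sigma(dy).
\end{equation}
The kernel is understood to be multiplied by $\psi(t|x-y|)-\psi(|x-y|/t)$, where $\psi$ is a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. All bounds are uniform in $0<t<1$, and $\NN$ is the least constant in \eqref{e:N}.

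A $T1$ theorem reduces \eqref{e:N} to the case in which $f$ is the indicator of a cube. A local $Tb$ theorem leaves the choice of the test function on each cube free. We allow any function that makes an angle bounded away from $\pi/2$ with the indicator.

\begin{definition}\label{d:test}
An operator $T_\sigma$ satisfies the \emph{local $Tb$ condition}, with constants $\Gamma$ and $\TT_b$, if each cube $Q$ supports a complex valued function $b_Q$ such that
\begin{gather}
\int_Qb_Q\,d\sigma=\sigma(Q),\qquad\int_Q|b_Q|^2\,d\sigma\le\Gamma\sigma(Q),\label{e:acc}\\
\int_Q|T_\sigma b_Q|^2\,dw\le\TT_b^2\,\sigma(Q).\label{e:test}
\end{gather}
The \emph{dual} condition asks for functions $b_Q^*$ with the same properties for the adjoint kernel, with $\sigma$ and $w$ exchanged.
\end{definition}

The functions attached to different cubes need not be related, and they may depend on the truncation. Nothing is assumed about $T_\sigma b_Q$ outside $Q$. The only other hypothesis is the $A_2$ condition without tails,
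\begin{equation}\label{e:A2}
\mathscr A_2\equiv\sup_Q\frac{\sigma(Q)\,w(Q)}{|Q|^{2d/n}}<\infty .
\end{equation}

\begin{theorem}\label{t:main}
Let $0<d\le n$ and $\Gamma\ge1$, and let $\sigma,w$ be weights on $\R^n$ with no common point mass. Then \eqref{e:N} holds if and only if \eqref{e:A2} holds and $\mathsf R_\sigma$ satisfies the local $Tb$ condition and its dual. For the best choice of $\TT_b$,
\[
\NN\simeq\mathscr A_2^{1/2}+\TT_b,
\]
with constants that depend only on $n$, $d$ and $\Gamma$.
\end{theorem}

Sufficiency holds for all complex kernels with $\lfloor d\rfloor+2$ derivatives, among them the Cauchy and Beurling kernels. The precise statement is Theorem~\ref{t:exact}. We do not treat common point masses, or exponents other than $2$.

Two special cases show how little has to be checked. Write $\mathsf R_Q=\mathbf 1_Q\mathsf R_\sigma\mathbf 1_Q$.

\begin{corollary}\label{c:main}
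Assume \eqref{e:A2}, and let $c,\lambda>0$. Suppose that each cube $Q$ has one of the following properties, and that the same is true with the weights exchanged.
\begin{enumerate}
\item Some $E\subset Q$ has $\sigma(E)\ge c\,\sigma(Q)$ and $\int_Q|\mathsf R_\sigma\mathbf 1_E|^2\,dw\le\lambda^2\sigma(Q)$.
\item The spectral measure of $\mathsf R_Q^*\mathsf R_Q$ at the vector $\mathbf 1_Q$ gives mass at least $c\,\sigma(Q)$ to $[0,\lambda^2]$.
\end{enumerate}
Then $\NN\le C(n,d,c)\{\mathscr A_2^{1/2}+\lambda\}$.
\end{corollary}

Indeed, take for $b_Q$ a multiple of $\mathbf 1_E$, or of the spectral projection of $\mathbf 1_Q$. Testing on $\mathbf 1_Q$ bounds the mean of the spectral measure in (2). The Corollary says that a bound on any fixed quantile is enough.

For the Hilbert transform, the two weight $T1$ theorem was conjectured by Nazarov, Treil and Volberg, and proved in \cite{LSSU,L,H}. In higher dimensions, Sawyer, Shen and Uriarte-Tuero \cite{SSU} assume energy conditions, which are not necessary for \eqref{e:N}, see \cite{S}. Lacey and Wick \cite{LW} derive the energy conditions when $d\ne n-1$ and both weights are uniformly of full dimension. Li, Shen, Sawyer and Wick \cite{LSSW} derive them when one weight lies on a $C^{1,\mathrm{Dini}}$ curve.

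Local $Tb$ theorems originate with Christ \cite{C}. For one non-doubling measure they are due to Nazarov, Treil and Volberg \cite{NTV}, with bounded test functions, and to Lacey and Martikainen \cite{LM}, with test functions in $L^2$. The closest earlier results are the two weight local $Tb$ theorems of Sawyer, Shen and Uriarte-Tuero \cite{SSUb} on the line, and of Grigoriadis, Paparizos, Sawyer, Shen and Uriarte-Tuero \cite{GPSSU} in $\R^n$. Both assume the energy conditions, and both need more than square integrability of the test functions. Theorem~\ref{t:main} removes these two assumptions, and in this respect it is new even for the Hilbert transform. The choice $b_Q=\mathbf 1_Q$ is allowed, but our purpose is the passage to arbitrary test functions.

\smallskip

The proof has these parts.
(1) We pass to a model operator on a tree of overlapping balls, with an error that is bounded in norm by $\mathscr A_2^{1/2}$. There are no random grids. This matters because a test function in $L^2$ can live entirely on the bad cubes of its own grid. The localized kernels are relatives of the suppressed kernels of Nazarov, Treil and Volberg \cite{V}, and the restriction to doubling balls is in the spirit of \cite{HLS}.
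(2) On a node of the tree, the contribution of distant mass is a polynomial. We use polynomial martingale differences, as in \cite{RSW}, and the embedding theorem of Culiuc and Treil \cite{CT}, as in \cite{BCTW}.
(3) A weight can lie very near the zero set of such a polynomial. This is the obstruction that \cite{LW} excludes by hypothesis. Lemma~\ref{l:remove} deletes the polynomial from the model on the scales that carry its energy, and so permits an induction on dimension.
(4) The induction gives a Cotlar inequality, Lemma~\ref{l:cotlar}, by which test functions can be restricted to smaller nodes. The use of Cotlar's inequality in local $Tb$ theorems comes from Hyt\"onen and Nazarov \cite{HN}.
(5) On subtrees where the test functions are nearly constant, testing on indicators follows by absorption. Two extrapolations in the manner of \cite{AHMTT}, one for each weight, remove this restriction.

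\section{Conventions}

\begin{itemize}
\item Norms $\norm\cdot$ and inner products are those of $L^2$, and $[f]_I$ is the average of $f$ over $I$. The measure is $\sigma$ for the arguments of an operator, and $w$ for its values. We write $\norm f_I=\norm{f\mathbf 1_I}$.
\item A \emph{tree} is a finite family of measurable sets, called \emph{nodes}, with a largest element, in which any two sets are nested or disjoint. The \emph{children} $\ch(I)$ are the maximal nodes strictly inside $I$. They need not cover $I$, and $I^\circ$ is the part that they leave uncovered.
\item We set $P_If=(f-[f]_I)\mathbf 1_I$ and $\Delta_I=P_I-\sum_{J\in\ch(I)}P_J$. The $\Delta_I$ are mutually orthogonal projections, and $P_I=\sum_{J\subset I}\Delta_J$.
\item A \emph{subtree} $\cS$ is a set of nodes that has a largest element, its root, and contains every node between two of its members. Its \emph{leaves}, always denoted by $L$, are the children of members of $\cS$ that are not themselves in $\cS$. They are disjoint.
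\item The Carleson embedding theorem states that, for $a_I\ge0$, the bounds $\sum_{J\subset I}a_J\le\sigma(I)$ imply $\sum_Ia_I|[f]_I|^2\le4\norm f^2$.
\end{itemize}

\subsection{Smooth Kernels}

Put $\kappa=\lfloor d\rfloor+2$. A \emph{smooth kernel} is a complex valued $K\in C^\kappa(\R^n\times\R^n)$ with
\begin{equation}\label{e:K}
|\partial_x^aK(x,y)|+|\partial_y^aK(x,y)|\le|x-y|^{-d-|a|},\qquad0\le|a|\le\kappa,
\end{equation}
which vanishes when $|x-y|$ is outside some compact subset of $(0,\infty)$. No estimate depends on that subset. Write $T_\sigma f(x)=\int K(x,y)f(y)\,\sigma(dy)$.

\begin{theorem}\label{t:exact}
Let $K$ be a smooth kernel, and let $\sigma,w$ satisfy \eqref{e:A2}. If $T_\sigma$ satisfies the local $Tb$ condition and its dual, then
\[
\norm{T_\sigma}_{L^2(\sigma)\to L^2(w)}\le C(n,d,\Gamma)\{\mathscr A_2^{1/2}+\TT_b\}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
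For sufficiency, apply Theorem~\ref{t:exact} to a fixed multiple of each component of the truncated Riesz kernel. Conversely, $b_Q=b_Q^*=\mathbf 1_Q$ gives $\TT_b\lesssim\NN$.

The necessity of \eqref{e:A2} is known, and here is a short proof. Decompose $Q\times Q$, less the diagonal, into Whitney products $E\times F$ of dyadic subcubes. These have a common side length $s$, and their distance is a large but bounded multiple of $s$. The kernel has nearly constant direction on $E\times F$, so $\sigma(E)w(F)\lesssim\NN s^d\sqrt{\sigma(E)w(F)}$. Sum by Cauchy--Schwarz for fixed $s$, and then sum over $s$. The diagonal is null for $\sigma\times w$, so $\sigma(Q)w(Q)\lesssim\NN|Q|^{d/n}\sqrt{\sigma(Q)w(Q)}$.
\end{proof}

\section{Model Operators}\label{s:model}

In \S\S\ref{s:model}--\ref{s:rough}, $\sigma$ and $w$ are measures on an abstract space, finite and positive on every node of a tree. Fix $\Lambda\ge1$ and $0<\theta\le1$, on which implied constants may depend. Each node has a \emph{scale} $\ell(I)>0$, which is at most half the scale of its parent. For $J\subset I$ write $r(J,I)=\ell(J)/\ell(I)$. We assume
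\begin{equation}\label{e:lower}
\sigma(J)\ge r(J,I)^\Lambda\sigma(I),\qquad w(J)\ge r(J,I)^\Lambda w(I).
\end{equation}

A \emph{space of polynomials for $w$} is a finite dimensional space $\mathcal V$, with a linear map $\rho:\mathcal V\to L^2(w)$ and a norm $|\cdot|_I$ for each node, such that
\begin{gather}
r(J,I)^\Lambda|q|_I\le|q|_J\le r(J,I)|q|_I,\qquad J\subset I,\label{e:contract}\\
\norm{P_I\rho q}^2\le w(I)|q|_I^2.\label{e:osc}
\end{gather}
No inequality opposite to \eqref{e:osc} is assumed. Let $V_I$ be the space of functions $(c+\rho q)\mathbf 1_I$, with $c\in\mathbb C$ and $q\in\mathcal V$. We are also given a space of polynomials $\mathcal V'$ for $\sigma$, with corresponding spaces $V_I'\subset L^2(\sigma)$.

\begin{definition}
A \emph{model} $M$ assigns to each node $I$ two functions $k_I\in L^2(w)$ and $k_I'\in L^2(\sigma)$, supported on $I$, with $\ip{k_I}{1}=\ip{1}{k_I'}$. On each child $J$ of $I$, the function $k_I$ equals a constant plus $\rho q_J$, where $q_J\in\mathcal V$ and
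\begin{equation}\label{e:size}
\norm{k_I}^2+\sum_{J\in\ch(I)}r(J,I)^{-\theta}w(J)|q_J|_J^2\le\sigma(I).
\end{equation}
The same is required of $k_I'$, with $\mathcal V'$ and with the measures exchanged. The \emph{order} of $M$ is $\dim\mathcal V+\dim\mathcal V'$. The operators of the model are
\[
M_If=[f]_Ik_I+\frac{\ip{P_If}{k_I'}}{w(I)}\mathbf 1_I,\qquad M^I=\sum_{J\subset I}M_J.
\]
\end{definition}

We have $\norm{M_I}\le2$. The adjoint $M_I^*$ is given by the same formula with the two sides exchanged, so $M^*$ is a model too. The basic structural fact is that
\begin{equation}\label{e:far}
(M^If-M^Jf)\mathbf 1_J\in V_J,\qquad J\subset I.
\end{equation}
For a subtree $\cS$, let $M_\cS$ be the model obtained by putting $k_I=k_I'=0$ for $I\notin\cS$. The same symbol denotes the operator $\sum_{I\in\cS}M_I$. Thus
\begin{equation}\label{e:split}
M^I=M_\cS^I+\sum_{L\subset I}M^L,\qquad I\in\cS.
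\end{equation}
The norm and the indicator testing constant of a model are
\[
\NN(M)=\max_I\norm{M^I},\qquad\TT(M)=\max_I\sigma(I)^{-1/2}\norm{M^I1}.
\]
Both are finite, because the tree is finite.

\begin{theorem}[Model $Tb$ Theorem]\label{t:model}
Let $M$ be a model of order $D$. Suppose that each node $I$ supports functions $b_I$ and $b_I^*$, of average one for $\sigma$ and for $w$ respectively, with
\begin{equation}\label{e:mtest}
\norm{b_I}^2+\norm{M^Ib_I}^2\le\Gamma\sigma(I),\qquad
\norm{b_I^*}^2+\norm{(M^I)^*b_I^*}^2\le\Gamma w(I).
\end{equation}
Then $\NN(M)\le C(D,\Lambda,\theta,\Gamma)$.
\end{theorem}

The proof uses the part of $M_\cS$ that oscillates inside the leaves of $\cS$,
\begin{equation}\label{e:X}
X_\cS f=\sum_LP_LM_\cS f=\sum_{I\in\cS}[f]_I\sum_LP_Lk_I.
\end{equation}
The projection $\sum_LP_L$ commutes with every $P_I$. Replacing $\rho$ by $\sum_LP_L\rho$, we see that $X_\cS$ is a model of the same order as $M$, with all $k_I'=0$. It satisfies
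\begin{equation}\label{e:Xtest}
\TT(X_\cS)\le\TT(M_\cS),\qquad\TT(X_\cS^*)=0.
\end{equation}
We write $X_\cS'$ for the model \eqref{e:X} formed from $M^*$.

\section{Removing a Polynomial}

Both of our inductions rest on the next Lemma. By symmetry, it has a version for $V_Q'$.

\begin{lemma}[Removal]\label{l:remove}
Let $M$ be a model of order $D$, let $u\in V_Q$ be non-constant, and let $0<\epsilon<1$. There is a subtree $\cS$ with root $Q$ for which the following hold.
\begin{enumerate}
\item $\sum_L\norm{P_Lu}^2\le4\epsilon^2\norm u^2$.
\item $\NN(X_\cS)+\NN(X_\cS')\lesssim1$.
\item There is a bounded multiple $\widehat M$ of a model of order $D-1$ such that $\norm{M_\cS^I-\widehat M^I}\le C_\epsilon$ for all $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=(c+\rho p)\mathbf 1_Q$, with $p\ne0$. The energy of $p$ on $I$ is
\[
E_I=\frac{\norm{P_I\rho p}^2}{w(I)|p|_I^2}\le1.
\]
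By \eqref{e:lower} and \eqref{e:contract},
\begin{equation}\label{e:Eslow}
E_J\le r(J,I)^{-3\Lambda}E_I,\qquad J\subset I.
\end{equation}
For $I\subset Q$ put
\[
y_I=\frac{\epsilon}{\ell(I)}\max_{I\subset J\subset Q}E_J\ell(J),\qquad\cS=\{I\subset Q:y_I<1\}.
\]
The number $y_I$ at least doubles from parent to child. So $\cS$ is a subtree with root $Q$, and for each $\gamma>0$,
\begin{equation}\label{e:ysum}
\sum_{I\in\cS}y_I^\gamma\mathbf 1_I\le C_\gamma.
\end{equation}
For each leaf $L$, fix a node $J(L)$ between $L$ and $Q$ with $r(L,J(L))\le\epsilon E_{J(L)}$.

\emph{Proof of (1).} Let $a_k(J)$ be the sum of $\norm{\Delta_I\rho p}^2$ over the descendants $I$ of $J$ of generation $k\ge0$. Then $a_k(J)\le4^{-k}w(J)|p|_J^2$, whence
\[
E_J\norm{P_J\rho p}^2=\frac{\bigl(\sum_ka_k(J)\bigr)^2}{w(J)|p|_J^2}
\le\Bigl(\sum_k2^{-k}a_k(J)^{1/2}\Bigr)^2\le2\sum_k2^{-k}a_k(J).
\]
The sum of this over $J\subset Q$ is at most $4\norm u^2$. On the other hand,
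\[
\sum_{L\,:\,J(L)=J}\norm{P_Lu}^2\le\epsilon^2E_J^2\,w(J)|p|_J^2=\epsilon^2E_J\norm{P_J\rho p}^2.
\]

\emph{An estimate for (2) and (3).} Fix a node $I_0$ and a function $f$. Let $I_J$ be the child of $I$ that contains $J$, and set
\[
F_J=\sum_{I\in\cS\,:\,J\subsetneq I\subset I_0}[f]_I\,q_{I_J}\in\mathcal V.
\]
Cauchy--Schwarz gives $|F_J|_J^2\lesssim\sum_Ir(J,I)^{-\theta/2}|[f]_I|^2|q_{I_J}|_J^2$. From \eqref{e:contract} and \eqref{e:size},
\[
\sum_{J\subsetneq I}r(J,I)^{-\theta}w(J)|q_{I_J}|_J^2\le2\sigma(I).
\]
Therefore, for any numbers $a_J\ge0$,
\begin{equation}\label{e:F}
\sum_Ja_Jw(J)|F_J|_J^2\lesssim\sum_{I\in\cS}|[f]_I|^2\sigma(I)\max_{J\subsetneq I}a_J\,r(J,I)^{\theta/2}.
\end{equation}
If the maximum is $O(y_I^\gamma)$ for some $\gamma>0$, the right side is $O(\norm f^2)$, by \eqref{e:ysum} and Carleson embedding.

\emph{Proof of (2).} We have $X_\cS^{I_0}f=\sum_LP_L\rho F_L$. So we use \eqref{e:F} with $a_J=1$ on leaves and $a_J=0$ otherwise. Let $L\subset I\in\cS$, and put $r=r(L,I)$. If $J(L)\supset I$, then $r\le y_I$. If $J(L)\subset I$, then \eqref{e:Eslow} gives $r\le\epsilon r^{-3\Lambda}E_I\le r^{-3\Lambda}y_I$. In either case $r\le y_I^{1/(3\Lambda+1)}$, as required. This inequality concerns only scales, so the same argument bounds $X_\cS'$.

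\emph{Proof of (3).} Choose linear functionals $\lambda_J$ on $\mathcal V$ with $\lambda_J(p)=1$ and $|\lambda_J(q)|\le|q|_J/|p|_J$. Define
\[
\widehat\rho q=\sum_J\Delta_J\rho\bigl(q-\lambda_J(q)p\bigr).
\]
This depends only on the class of $q$ in $\widehat{\mathcal V}=\mathcal V/\mathbb Cp$, and $|q-\lambda_J(q)p|_J$ is at most twice the quotient norm of $q$. It follows that $\widehat{\mathcal V}$, with three times the quotient norms, satisfies \eqref{e:contract} and \eqref{e:osc}. For $I\in\cS$, keep $k_I'$ and replace $k_I$ by
\[
\widehat k_I=k_I-\sum_{J\in\ch(I)}P_J(\rho-\widehat\rho)q_J.
\]
The integral is unchanged, and \eqref{e:size} holds up to a constant. This defines $\widehat M$. Finally,
\[
\norm{(M_\cS^{I_0}-\widehat M^{I_0})f}^2=\sum_J|\lambda_J(F_J)|^2\norm{\Delta_J\rho p}^2\le\sum_JE_Jw(J)|F_J|_J^2.
\]
Use \eqref{e:F} with $a_J=E_J$. For $\gamma=\theta/(6\Lambda)$, the bound \eqref{e:Eslow} gives $E_Jr(J,I)^{\theta/2}\le E_J^\gamma r(J,I)^{\theta/2}\le E_I^\gamma\le(y_I/\epsilon)^\gamma$.
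\end{proof}

\section{Testing on Indicators}

In this section and the next, implied constants may also depend on the order $D$.

\begin{proposition}\label{p:T1}
Every model satisfies $\NN(M)\lesssim1+\TT(M)+\TT(M^*)$.
\end{proposition}

Let $\mathsf E_I$ be the orthogonal projection onto $V_I$, and set
\[
\mathsf D_I=\mathbf 1_{I^\circ}+\sum_{J\in\ch(I)}\mathsf E_J-\mathsf E_I.
\]
The projections $\mathsf E_Q$ and $\mathsf D_I$, $I\subset Q$, form an orthogonal decomposition of $L^2(Q,w)$. Define $\mathsf E_I'$ and $\mathsf D_I'$ in the same way for $\sigma$. We need a form of the embedding theorem of \cite{CT}. The proof below follows the idea of that paper.

\begin{lemma}[Embedding]\label{l:embed}
Let $A_I$ be non-negative quadratic forms on $V_I'$, with $\sum_{J\subset I}A_J(u\mathbf 1_J)\le\norm u^2$ for all $I$ and $u\in V_I'$. Then $\sum_IA_I(\mathsf E_I'f)\lesssim\norm f^2$.
\end{lemma}

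\begin{proof}
Let $0\le N_I\le1$ be the operator on $V_I'$ that represents the sum in the hypothesis. For $t\ge0$, the minimum
\[
B_I(t)=\min_{u\in V_I'}\bigl\{\norm{f-u}_I^2+t\ip{N_Iu}{u}\bigr\}\le\norm f_I^2
\]
is attained at $u_I(t)=(1+tN_I)^{-1}\mathsf E_I'f$. Restricting $u_I(t)$ to the children shows that $B_I(t)\ge tA_I(u_I(t))+\sum_{J\in\ch(I)}B_J(t)$. Hence $\sum_IA_I(u_I(t))\le\norm f^2$ for $t\ge1$.

Now $\det(1+tN_I)\,u_I(t)$ is a polynomial in $t$ of degree at most $D$, and the determinant lies in $[1,3^{D+1}]$ for $0\le t\le2$. By Lagrange interpolation, $\mathsf E_I'f=u_I(0)$ is a combination, with bounded coefficients, of the values of $u_I$ at $D+1$ fixed points of $[1,2]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:T1}]
Let $\mathscr P$ be the largest norm of $M^I$ restricted to $V_I'$, or of $(M^I)^*$ restricted to $V_I$. We first show that
\begin{equation}\label{e:Tp}
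\NN(M)\lesssim1+\mathscr P.
\end{equation}
By \eqref{e:far} and its dual, $\mathsf D_JM^Q=\mathsf D_JM^J$ and $M^Q\mathsf D_I'=M^I\mathsf D_I'$ for $I,J\subset Q$. Expand $f$ and $g$. Pairs of disjoint nodes contribute nothing, and the remaining terms telescope to
\begin{align*}
\ip{M^Qf}{g}={}&\ip{M^Q\mathsf E_Q'f}{\mathsf E_Qg}+\sum_{I\subset Q}\ip{M^I\mathsf D_I'f}{\mathsf D_Ig}\\
&+\sum_{I\subset Q}\ip{M^I\mathsf E_I'f}{\mathsf D_Ig}+\sum_{I\subset Q}\ip{M^I\mathsf D_I'f}{\mathsf E_Ig}.
\end{align*}
The first line is $O(1+\mathscr P)\norm f\norm g$, because $M^I=M_I+\sum_{J\in\ch(I)}M^J$ and $\mathbf 1_J\mathsf D_I'f\in V_J'$. For $u\in V_I'$ we have
\[
\sum_{J\subset I}\norm{\mathsf D_JM^Ju}^2\le\norm{M^Iu}^2\le\mathscr P^2\norm u^2.
\]
So Lemma~\ref{l:embed} bounds the third term, and the fourth is dual to it. This proves \eqref{e:Tp}.

Put $\TT=\TT(M)+\TT(M^*)$. If $D=0$, then $\mathscr P\le\TT$ and we are done. Otherwise we use induction on $D$. Given a non-constant $u\in V_Q$, apply Lemma~\ref{l:remove}. By \eqref{e:split}, the testing constants of $M_\cS$ and $M_\cS^*$ are at most $2\TT$. The induction hypothesis, applied to $\widehat M$, then gives $\norm{M_\cS}\le C_\epsilon(1+\TT)$. On each leaf write $u=[u]_L+P_Lu$. Using \eqref{e:split} again,
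\[
\norm{(M^Q)^*u}\le\{C_\epsilon(1+\TT)+\TT+2\epsilon\NN(M)\}\norm u.
\]
The same bound holds on $V_Q'$. Insert it into \eqref{e:Tp}, and take $\epsilon$ small enough to absorb the last term.
\end{proof}

\section{Rough Test Functions}\label{s:rough}

We prove Theorem~\ref{t:model} by induction on $D$. Fix a model that satisfies \eqref{e:mtest}, and assume the Theorem, with every value of $\Gamma$, for all smaller orders. Implied constants may now depend on $\Gamma$.

\subsection{The Cotlar Inequality}

\begin{lemma}[Cotlar Inequality]\label{l:cotlar}
For all $f$, and all nodes $Q\subset I$,
\begin{equation}\label{e:cotlar}
\norm{M^Qf}\lesssim\norm{M^If}_Q+\norm f_Q.
\end{equation}
Consequently, for every subtree $\cS$ and every $I\in\cS$,
\begin{equation}\label{e:cotlar2}
\norm{M_\cS^If}\lesssim\norm{M^If}+\norm f_I.
\end{equation}
\end{lemma}

\begin{proof}
We claim that for each $u\in V_Q$ there is a function $g$ on $Q$ with
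\begin{equation}\label{e:g}
|\ip ug|\ge\tfrac12\norm u^2,\qquad\norm g+\norm{(M^Q)^*g}\lesssim\norm u.
\end{equation}
Granting this, take $u=(M^If-M^Qf)\mathbf 1_Q$, as \eqref{e:far} allows. Since $\ip ug=\ip{M^If}{g}-\ip{f}{(M^Q)^*g}$, we get $\norm u\lesssim\norm{M^If}_Q+\norm f_Q$, which gives \eqref{e:cotlar}. Summing its square over the leaves gives \eqref{e:cotlar2}.

If $u$ is constant, as it must be when $D=0$, take $g=ub_Q^*$. Otherwise let $\cS$ and $\widehat M$ come from Lemma~\ref{l:remove}, with $\epsilon=1/(8\sqrt\Gamma)$. We check that $\widehat M$ has test functions. For $I\in\cS$ put $v=M_\cS^Ib_I$. Off the leaves, $v=M^Ib_I$. On a leaf $L\subset I$ we have $v=M^Ib_I-M^Lb_I$, and pairing with $b_L^*$ yields
\[
[v]_Lw(L)=\ip{M^Ib_I}{b_L^*}-\ip{b_I}{(M^L)^*b_L^*}-\ip{P_Lv}{b_L^*}.
\]
Hence $\norm v_L\lesssim\norm{M^Ib_I}_L+\norm{b_I}_L+\norm{P_Lv}$. Square and sum over $L$. By Lemma~\ref{l:remove}(2) the result is $\norm v^2\lesssim\sigma(I)$. By Lemma~\ref{l:remove}(3), also $\norm{\widehat M^Ib_I}^2\lesssim\sigma(I)$. The dual estimate is proved in the same way, and $\widehat M^I=0$ for the other nodes inside $Q$. So the induction hypothesis applies to $\widehat M$ on the tree below $Q$, and we conclude that $\norm{M_\cS}\lesssim1$.

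Now let $g=[u]_Lb_L^*$ on each leaf $L$, and $g=u$ elsewhere. Then $\norm g\le\sqrt\Gamma\norm u$, and by Lemma~\ref{l:remove}(1),
\[
|\ip ug|\ge(1-4\epsilon^2-2\epsilon\sqrt\Gamma)\norm u^2\ge\tfrac12\norm u^2.
\]
Moreover $(M^Q)^*g=M_\cS^*g+\sum_L[u]_L(M^L)^*b_L^*$ has norm $O(\norm u)$. This proves \eqref{e:g}.
\end{proof}

\subsection{Flat Subtrees}

Let $0<\delta<1$. Call a subtree $\cS$ \emph{$\sigma$-flat} if each $I\in\cS$ supports a function $\beta$ with $[\beta]_I=1$ and
\begin{equation}\label{e:flat}
\norm\beta^2+\norm{M^I\beta}^2\le C_1\sigma(I),\qquad
\sum_{J\in\cS\,:\,J\subset I}\norm{\Delta_J\beta}^2\le\delta^2\sigma(I).
\end{equation}
The constant $C_1$ is fixed in the next proof, and does not depend on $\delta$. The dual notion is called \emph{$w$-flat}. Both properties pass to smaller subtrees.

\begin{lemma}[Extrapolation]\label{l:extra}
For every subtree $\cS_0$,
\[
\TT(M_{\cS_0})\le C_\delta\bigl(1+\max\{\norm{M_\cS}:\cS\subset\cS_0\text{ is $\sigma$-flat}\}\bigr).
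\]
The dual estimate holds with $w$-flat subtrees.
\end{lemma}

\begin{proof}
Fix $F\in\cS_0$ and write $b=b_F$. For $I\subset F$ set
\[
A(I)=\sum_{I\subset J\subset F}\frac{\norm{\Delta_Jb}^2}{\sigma(J)}.
\]
Let $H=16\Gamma^2$. The stopping nodes are the maximal $G\subset F$ for which
\[
|[b]_G|<\tfrac12,\quad\text{or}\quad\norm b_G^2+\norm{M^Fb}_G^2>H\sigma(G),\quad\text{or}\quad A(G)>H.
\]
If $U$ is the union of those of the first kind, then
\[
\sigma(F)=\int b\,d\sigma\le\tfrac12\sigma(F)+\sqrt{\Gamma\sigma(F)\sigma(F\setminus U)},
\]
so $\sigma(F\setminus U)\ge\sigma(F)/(4\Gamma)$. Each of the other two kinds has total measure at most $\Gamma\sigma(F)/H$. Thus
\begin{equation}\label{e:stop}
\sum_G\sigma(G)\le\Bigl(1-\frac1{8\Gamma}\Bigr)\sigma(F).
\end{equation}

Consider the nodes of $\cS_0$ that lie in $F$ and in no stopping node. Sort them by the value of $\lfloor4A(I)/\delta^2\rfloor$, into at most $1+4H/\delta^2$ classes. Each class is a union of subtrees with disjoint roots. Remove these roots, whose operators sum to one of norm at most $2$. What remains is a union of subtrees $\cS$, again with disjoint roots, and
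\[
\sum_{J\in\cS}\frac{\norm{\Delta_Jb}^2}{\sigma(J)}\mathbf 1_J\le\frac{\delta^2}4.
\]
For $I\in\cS$, the function $\beta=b\mathbf 1_I/[b]_I$ therefore satisfies the second condition in \eqref{e:flat}. It satisfies the first by \eqref{e:cotlar} and the stopping rule, and this fixes $C_1$. So each such $\cS$ is $\sigma$-flat.

Let $m$ be the maximum in the Lemma. Using \eqref{e:stop} for the part of the operator inside the stopping nodes, we get
\[
\norm{M_{\cS_0}^F1}\le\Bigl\{C_\delta(1+m)+\Bigl(1-\frac1{8\Gamma}\Bigr)^{1/2}\TT(M_{\cS_0})\Bigr\}\sigma(F)^{1/2}.
\]
Take the maximum over $F$, and absorb the last term.
\end{proof}

\begin{lemma}[Flat Estimate]\label{l:flat}
If $\delta$ is small enough, every $\sigma$-flat subtree satisfies
\begin{equation}\label{e:flatest}
\NN(X_\cS)\lesssim1,\qquad\TT(M_\cS)\lesssim1+\delta\NN(M_\cS)+\NN(X_\cS'),
\end{equation}
with constants independent of $\delta$. The dual estimates hold for $w$-flat subtrees.
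\end{lemma}

\begin{proof}
Take $I\in\cS$ and $\beta$ as in \eqref{e:flat}. Write $\beta=\mathbf 1_I+\beta'+\beta''$, where $\beta''=\sum_LP_L\beta$. Then $\norm{\beta'}\le\delta\sigma(I)^{1/2}$. By \eqref{e:cotlar2},
\[
\norm{X_\cS^I\beta}\le\norm{M_\cS^I\beta}\lesssim\sigma(I)^{1/2}.
\]
By \eqref{e:X} we have $X_\cS^I\beta''=0$, and so $\TT(X_\cS)\le C+\delta\NN(X_\cS)$. For small $\delta$, Proposition~\ref{p:T1} and \eqref{e:Xtest} give the first estimate. The second follows from the identity $M_\cS^I\beta''=((X_\cS')^I)^*\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:model}}

Fix $\delta$ so small that Lemma~\ref{l:flat} holds, and that the terms $\delta\NN(M_\cS)$ below can be absorbed.

Suppose first that $\cS$ is both $\sigma$-flat and $w$-flat. Then $\NN(X_\cS)+\NN(X_\cS')\lesssim1$. Proposition~\ref{p:T1}, with \eqref{e:flatest} and its dual, gives $\NN(M_\cS)\lesssim1+\delta\NN(M_\cS)$. Hence $\NN(M_\cS)\lesssim1$.

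Next let $\cS$ be only $\sigma$-flat. Its $w$-flat subtrees fall under the first case, so $\TT(M_\cS^*)\le C_\delta$ by Lemma~\ref{l:extra}. Then $\NN(X_\cS')\le C_\delta$, by the dual of \eqref{e:Xtest} and Proposition~\ref{p:T1}. Now \eqref{e:flatest} and Proposition~\ref{p:T1} give $\NN(M_\cS)\le C_\delta+C\delta\NN(M_\cS)$. Hence $\NN(M_\cS)\le C_\delta$. The same holds for $w$-flat subtrees.

Finally, apply Lemma~\ref{l:extra} to the whole tree. It bounds $\TT(M)$ and $\TT(M^*)$, and Proposition~\ref{p:T1} completes the induction.\qed

\section{The Reduction to a Model}\label{s:reduce}

We prove Theorem~\ref{t:exact}. We may assume that both weights are nonzero. Multiplying $\sigma$ by a constant, we may also assume $\mathscr A_2^{1/2}+\TT_b=1$. The letters $r,s,t$ now denote integer powers of $2$. Use a smooth partition of unity to write $K=\sum_sK_s$, with $K_s$ supported where $s/2<|x-y|<2s$. Let $T_s$ be the operator with kernel $K_s$, and fix $s_0$ so that $K_s=0$ for $s<s_0$.

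\subsection{Regular Balls}

Put $c_n=1/(8\sqrt n)$ and
\[
\alpha(x,\varrho)=\varrho^{-2d}\sigma(B(x,\varrho))\,w(B(x,\varrho))\lesssim1,\qquad\varrho>0.
\]
The ball $B(z,r)$ is \emph{regular} if $\alpha(z,c_nr)>0$ and $\alpha(z,c_nt)/t\le\alpha(z,c_nr)/r$ for all $t\ge r$. There are arbitrarily large regular balls about any center, since $\alpha(z,c_nt)/t$ is eventually positive and tends to zero. For a regular ball,
\begin{equation}\label{e:doubling}
\sigma(B(z,t))\lesssim(t/r)^{2d+1}\sigma(B(z,c_nr)),\qquad t\ge r,
\end{equation}
and likewise for $w$. For a ball $A=B(z_A,r_A)$ set
\[
\delta_A(x)=(r_A-|x-z_A|)_+,\qquad\varphi_A=(\delta_A/r_A)^2.
\]
If $A$ is regular, then $\int\varphi_A\,d\sigma\simeq\sigma(CA)$ for any fixed $C\ge1$, and likewise for $w$.

\begin{lemma}[Splitting]\label{l:split}
For each regular ball $A$ with $r_A\ge s_0$ there is a finite decomposition
\[
\varphi_A=\varphi_A^\circ+\sum_Bh_B\varphi_B,\qquad\varphi_A^\circ\ge0,
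\]
into regular balls $B$ with $s_0\le r_B\le r_A/8$. Those of a given radius have bounded overlap. For $s\ge s_0$ write $\Phi_s=\varphi_A^\circ+\sum_{r_B\le s}h_B\varphi_B$. Then
\begin{gather}
\delta_A\ge7r_B\quad\text{and}\quad(r_B/r_A)^C\le h_B\le\Phi_{r_B}\quad\text{on }B,\label{e:whitney}\\
\Phi_s(x)\,\alpha(x,8s)\lesssim\varphi_A(x)\min\{1,s/\delta_A(x)\}^{\theta_0},\qquad x\in A.\label{e:decay}
\end{gather}
The constants $C$ and $0<\theta_0<1$ depend only on $n$ and $d$.
\end{lemma}

\begin{proof}
Start from $\Phi_{r_A}=\varphi_A$, and let $s$ decrease to $s_0$. At scale $s$, choose a maximal $s/2$-separated set among the points $z$ for which $\delta_A(z)\ge8s$ and $B(z,s)$ is regular. For the resulting balls $B=B(z,s)$, put
\[
h_B=c\inf_B\Phi_s,\qquad\Phi_{s/2}=\Phi_s-\sum_{r_B=s}h_B\varphi_B.
\]
Here $1/(4c)$ is a bound for the overlap, so that $\Phi_{s/2}\ge\frac34\Phi_s$. Set $\varphi_A^\circ=\Phi_{s_0/2}$. This gives \eqref{e:whitney}.

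We claim that $|\nabla\Phi_s|\le\Phi_s\max\{2/\delta_A,1/s\}$ almost everywhere on $A$. This holds for $\varphi_A$. If it holds for $\Phi_s$, then on the balls of radius $s$ we have $|\nabla\Phi_{s/2}|\le\frac32\Phi_s/s\le2\Phi_{s/2}/s$, and elsewhere nothing changes. The claim follows, and it shows that $h_B\simeq\Phi_s$ on $B$. By maximality of the centers, there is thus a $c'>0$ with
\begin{equation}\label{e:loss}
\Phi_{s/2}(x)\le(1-c')\Phi_s(x)\quad\text{if $\delta_A(x)\ge8s$ and $B(x,s)$ is regular.}
\end{equation}

It suffices to prove \eqref{e:decay} when $s$ is much smaller than $\delta_A(x)$. Let $t$ be the largest scale with $8t\le\delta_A(x)$, and let $N$ be the number of regular balls $B(x,r)$ with $s<r\le t$. Consider $\mu(r)=\max_{r'\ge r}\alpha(x,c_nr')/r'$. We have $\mu(t)\lesssim1/t$ and $\mu(r)\le2^{2d+1}\mu(2r)$. Also, $\mu(r)=\mu(2r)$ unless $B(x,r)$ is regular. Hence
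\[
\alpha(x,8s)\lesssim\min\bigl\{1,2^{(2d+1)N}s/t\bigr\}\le\bigl(2^{(2d+1)N}s/t\bigr)^{\theta_0}.
\]
By \eqref{e:loss}, $\Phi_s(x)\le(1-c')^N\varphi_A(x)$. Choose $\theta_0$ so that $2^{(2d+1)\theta_0}(1-c')\le1$.
\end{proof}

\subsection{The Tree}

Take a large regular ball $A_0$ centered at the origin, and apply Lemma~\ref{l:split} repeatedly. The process ends, because radii are at least $s_0$. Nodes are indexed by the chains $A_0,\dots,A_j$ in which each ball comes from the splitting of the previous one. We denote a node by its last ball $A$, although different nodes may have the same ball. Set $c_A=h_{A_1}\cdots h_{A_j}$ and $\ell(A)=r_A$.

For each chain take a separate copy $A^\circ$ of its last ball, carrying the measures $c_A\varphi_A^\circ\sigma$ and $c_A\varphi_A^\circ w$. Let $\Omega$ be the disjoint union of these copies, with measures $\tilde\sigma$ and $\tilde w$. As a subset of $\Omega$, the node $A$ is the union of $J^\circ$ over $A$ and its descendants $J$. Each $\xi\in\Omega$ has a position $x\in\R^n$. By construction,
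\begin{equation}\label{e:push}
\text{the position map sends $\tilde\sigma|_A$ to $c_A\varphi_A\sigma$, and $\tilde w|_A$ to $c_A\varphi_Aw$.}
\end{equation}
We regard functions on $\R^n$ as functions on $\Omega$. From now on, averages, norms and the projections $P_A$, $\Delta_A$ refer to $\tilde\sigma$ and $\tilde w$.

Let $\mathcal V=\mathcal V'$ consist of the polynomials of degree less than $\kappa$, modulo constants. Let $\rho$ evaluate the representative that vanishes at the origin, and put $|q|_A=2r_A\sup_A|\nabla q|$. Then \eqref{e:contract} and \eqref{e:osc} hold if $\Lambda$ is large. For a parent and child, \eqref{e:lower} follows from \eqref{e:doubling} and \eqref{e:whitney}, after constants are absorbed into $\Lambda$. The general case follows by multiplication.

\subsection{The Localized Operators}

For $x$ in the ball $A$ define
\begin{gather*}
m_A(x,y)=r_A^{-2}\bigl(\min\{\delta_A(x),\delta_A(y)\}-|x-y|\bigr)_+^2,\qquad
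\chi_A(x,y)=\frac{m_A(x,y)}{\varphi_A(x)},\\
T^Af(x)=\int K(x,y)\chi_A(x,y)f(y)\,\sigma(dy).
\end{gather*}
We view $T^A$ as an operator from $L^2(\varphi_A\sigma)$ to $L^2(\varphi_Aw)$. Since $m_A$ is symmetric, its adjoint is obtained from the adjoint kernel by the same formula. The function $\chi_A$ vanishes unless $|x-y|<\min\{\delta_A(x),\delta_A(y)\}$, in which case $\delta_A(x)\simeq\delta_A(y)$. Moreover,
\begin{equation}\label{e:chi}
0\le1-\chi_A\le\min\Bigl\{1,\frac{4|x-y|}{\delta_A(x)}\Bigr\},\qquad
|\nabla\chi_A|\lesssim\min\Bigl\{\frac1{|x-y|},\frac1{\delta_A(x)}\Bigr\}.
\end{equation}

For a function $f$ on $\R^n$, define a function on $\Omega$ by
\[
S_Af=\mathbf 1_AT^Af-\sum_{B\in\ch(A)}\mathbf 1_BT^Bf,
\]
where the indicators are those of nodes. Then $\mathbf 1_QT^Qf=\sum_{A\subset Q}S_Af$ for each node $Q$. Extend $S_A$ to $L^2(A,\tilde\sigma)$ by first taking the conditional expectation given the position.

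The function $S_A1$ is not a polynomial on the children of $A$, so we correct it. Let $p_A$ be the Taylor polynomial of $\sum_{s>r_A}T_s1$ at $z_A$, of degree less than $\kappa$, and put
\[
\gamma_A=P_A\bigl(T_\sigma1-p_A-T^A1\bigr).
\]
For a given node $A$, let $\Pi_0$ be multiplication by $\mathbf 1_A$. For $k\ge1$, let $\Pi_k$ be the sum of $P_J$ over the descendants $J$ of $A$ of generation $k$. All the kernel estimates that we need are in the next Lemma, which is proved in \S\ref{s:kernel}.

\begin{lemma}\label{l:kernel}
There is a $\theta=\theta(n,d)\in(0,1]$ such that, for all nodes $A$ and $k\ge0$,
\begin{gather}
\norm{S_A\Pi_k}+\norm{\Pi_kS_A}\lesssim2^{-\theta k},\label{e:k1}\\
\norm{\Pi_k\gamma_A}\lesssim2^{-\theta k}\tilde\sigma(A)^{1/2},\label{e:k2}\\
\sum_{B\in\ch(A)}(r_A/r_B)^\theta\,\tilde w(B)\,|p_B-p_A|_B^2\lesssim\tilde\sigma(A).\label{e:k3}
\end{gather}
\end{lemma}

Now define
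\[
k_A=S_A1+\gamma_A-\sum_{B\in\ch(A)}\gamma_B.
\]
On a child $B$, this equals $p_B-p_A$ plus a constant. Define $S_A'$, $\gamma_A'$ and $k_A'$ in the same way from the adjoint kernel. By \eqref{e:push}, $\ip{S_Af}{1}=\ip{f}{S_A'1}$ for functions $f$ on $\R^n$. In particular $\ip{k_A}{1}=\ip{1}{k_A'}$. By Lemma~\ref{l:kernel} and its dual, these functions define a bounded multiple $M$ of a model, whose order depends only on $n$ and $d$.

\begin{lemma}[Comparison]\label{l:compare}
For each node $Q$ and each $f\in L^2(\varphi_Q\sigma)$, we have $\norm{T^Qf-M^Qf}_Q\lesssim\norm f_Q$. The dual estimate also holds.
\end{lemma}

\begin{proof}
Let $g\in L^2(Q,\tilde w)$ be arbitrary. For $A\subset Q$,
\[
\ip{S_Af}{g}=[f]_A\ip{S_A1}{g}+\ip{P_Af}{S_A'1}\overline{[g]_A}+\ip{S_AP_Af}{P_Ag}.
\]
Let $\Delta_{A,k}$ be the sum of $\Delta_J$ over the descendants of $A$ of generation $k$, so that $\Delta_{A,k}=\Pi_k\Delta_{A,k}$. By \eqref{e:k1}, the last term is at most a constant times
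\[
\sum_{k,l\ge0}2^{-\theta\max\{k,l\}}\norm{\Delta_{A,k}f}\,\norm{\Delta_{A,l}g}.
\]
The sum of this over $A\subset Q$ is $O(\norm f_Q\norm g)$.

The first two terms become $\ip{M_Af}{g}$ when $S_A1$ and $S_A'1$ are replaced by $k_A$ and $k_A'$. Summed over $A$, the first replacement changes the total by
\[
[f]_Q\ip{\gamma_Q}{g}+\sum_{A\subset Q}\sum_{B\in\ch(A)}([f]_B-[f]_A)\ip{\gamma_B}{g}.
\]
We have $\sum\tilde\sigma(B)|[f]_B-[f]_A|^2\le\norm f_Q^2$. Since $\gamma_B$ has mean zero, \eqref{e:k2} gives
\[
\sum_{B\subset Q}\frac{|\ip{\gamma_B}{g}|^2}{\tilde\sigma(B)}\lesssim\sum_{B\subset Q}\sum_k2^{-\theta k}\norm{\Delta_{B,k}g}^2\lesssim\norm g^2.
\]
So this change is $O(\norm f_Q\norm g)$. The second replacement is estimated in the same way, with $f$ and $g$ exchanged.
\end{proof}

\subsection{The Test Functions}

Fix a node $A$. Let $N$ be a large integer, and divide the region between the cubes with center $z_A$ and side lengths $2c_nr_A$ and $4c_nr_A$ into $N$ shells of equal width. One of these has $\sigma$-measure at most $\sigma(A)/N$. Let $Q$ be its outer cube, so that $B(z_A,c_nr_A)\subset Q$ and $\delta_A\ge\frac34r_A$ on $Q$. Take $0\le\zeta\le1$, supported in $Q$ and equal to $1$ on the inner cube of the shell, with $|\nabla\zeta|\lesssim N/r_A$. By \eqref{e:acc} and \eqref{e:doubling},
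\[
\Bigl|\int(1-\zeta)b_Q\,d\sigma\Bigr|\le\bigl(\Gamma\sigma(Q)\sigma(A)/N\bigr)^{1/2}\le\tfrac12\sigma(Q)
\]
for a suitable $N=N(n,d,\Gamma)$. Hence $b=\zeta b_Q/\varphi_A$ has $|[b]_A|\gtrsim1$ and $\norm b_A^2\lesssim\tilde\sigma(A)$. For $x\in A$ and $y\in Q$, \eqref{e:chi} gives
\[
\Bigl|\chi_A(x,y)\frac{\zeta(y)}{\varphi_A(y)}-\frac{\zeta(x)}{\varphi_A(x)}\Bigr|\lesssim\frac{|x-y|}{r_A}.
\]
Therefore
\[
|T^Ab(x)|\lesssim\mathbf 1_Q(x)|T_\sigma b_Q(x)|+\sum_{s\le4r_A}\frac s{r_A}\,s^{-d}\int_{B(x,2s)}|b_Q|\,d\sigma.
\]
By \eqref{e:A2}, the averaging operators on the right are uniformly bounded from $L^2(\sigma)$ to $L^2(w)$; see \eqref{e:schur} below. With \eqref{e:test}, this shows $\norm{T^Ab}_A^2\lesssim\tilde\sigma(A)$. By Lemma~\ref{l:compare}, the function $b\mathbf 1_A/[b]_A$ satisfies the first half of \eqref{e:mtest}, with a new constant. The second half is dual.

Theorem~\ref{t:model} now gives $\NN(M)\lesssim1$. Apply Lemma~\ref{l:compare} at the root. For bounded $f,g$ with compact support, it gives
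\[
\Bigl|\iint K(x,y)m_{A_0}(x,y)f(y)\overline{g(x)}\,\sigma(dy)\,w(dx)\Bigr|\lesssim\norm f_{L^2(\sigma)}\norm g_{L^2(w)}.
\]
As $r_{A_0}\to\infty$, we have $m_{A_0}\to1$ locally uniformly. This proves Theorem~\ref{t:exact}, subject to Lemma~\ref{l:kernel}.

\section{Proof of Lemma~\ref{l:kernel}}\label{s:kernel}

The factor $c_A$ is common to all the measures on the node $A$, so we take $c_A=1$. Write $\delta=\delta_A$ and $r=r_A$. We use two observations.

First, let $Z$ be a set of pairs $(x,y)$ with $|x-y|<4s$, with sections $Z_x$, and let $G\ge0$. Cauchy--Schwarz and Fubini give
\begin{multline}\label{e:schur}
\int G(x)\Bigl(s^{-d}\int_{Z_x}|f|\,d\sigma\Bigr)^2w(dx)\\
\lesssim\int|f(y)|^2\sup_{x\,:\,(x,y)\in Z}G(x)\alpha(x,8s)\;\sigma(dy).
\end{multline}
Second, by \eqref{e:whitney}, a descendant $J$ of $A$ of generation $k\ge1$ has $r_J\le2^{-k}\delta$ throughout its ball, and $\delta$ is comparable to a constant there.

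\subsection{The Estimate \eqref{e:k1}}

Let $\xi$ be a point of the node $A$, with position $x$. The kernel of $S_A$ against $\sigma$ is $\sum_sH_s(\xi,y)$, where $H_s=K_s(\chi_A-\chi_B)$ on a child $B$, and $H_s=K_s\chi_A$ on $A^\circ$. Put $\mu_s(\xi)=\min\{1,s/\delta_B(x)\}$ on $B$, and $\mu_s=1$ on $A^\circ$. Since $\delta_B\le\delta$, \eqref{e:chi} gives
\begin{equation}\label{e:H}
|H_s|+s|\nabla_xH_s|+s|\nabla_yH_s|\lesssim s^{-d}\mu_s(\xi).
\end{equation}
On the support of $H_s$ we have $s\lesssim\delta(x)\simeq\delta(y)$.

The position map sends the measure $\mu_s^2\tilde w|_A$ to $G_sw$, where
\[
G_s=\varphi_A^\circ+\sum_Bh_B\varphi_B\min\{1,s/\delta_B\}^2\lesssim\sum_{t\ge s}(s/t)^2\Phi_t.
\]
Here we used \eqref{e:whitney} and bounded overlap for the balls with $r_B>s$. Let $\gamma=\min\{1,1/(2d)\}$ and $\theta_1=\gamma\theta_0$. For $t\ge s$ we have $\alpha(x,8s)\lesssim\alpha(x,8s)^\gamma\le(t/s)\alpha(x,8t)^\gamma$. Together with \eqref{e:decay} and $\Phi_t\le\varphi_A$, this gives
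\begin{equation}\label{e:G}
G_s(x)\alpha(x,8s)\lesssim\varphi_A(x)\sum_{t\ge s}\frac st\Bigl(\frac t{\delta(x)}\Bigr)^{\theta_1}\lesssim\varphi_A(x)\Bigl(\frac s{\delta(x)}\Bigr)^{\theta_1}.
\end{equation}

Let $Z^s$ be the set of pairs with $|x-y|<4s$ and $s\lesssim\delta(x)\simeq\delta(y)$. Consider the positive operators
\[
W_kf(\xi)=\sum_s\min\Bigl\{1,\frac{2^{-k}\delta(x)}s\Bigr\}\mu_s(\xi)\,s^{-d}\int_{Z^s_x}|f|\,d\sigma.
\]
Apply Cauchy--Schwarz in $s$, with the summable weights $(s/\delta(x))^{\theta_1/2}$. Then \eqref{e:schur} and \eqref{e:G} give
\begin{align*}
\norm{W_kf}_A^2&\lesssim\int|f|^2\sum_{s\lesssim\delta}\min\Bigl\{1,\frac{2^{-k}\delta}s\Bigr\}^2\Bigl(\frac s\delta\Bigr)^{\theta_1/2}\varphi_A\,d\sigma\\
&\lesssim2^{-k\theta_1/2}\norm f_A^2.
\end{align*}
Since $|S_Af|\lesssim W_0f$, the operator $S_A$ is bounded, and this settles $k=0,1$.

Let $k\ge2$, and let $J$ be a descendant of generation $k$, inside the child $B$. Then $\delta_B$, and hence $\mu_s$, is comparable to a constant on $J$. To estimate $P_JS_Af$, subtract from each $H_s$ with $s\ge r_J$ its value at $x=z_J$. By \eqref{e:H} this gains the factor $r_J/s$, and so $\norm{P_JS_Af}\lesssim\norm{W_kf}_J$.

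Finally let $F=\Pi_kF$, so that $F$ has $\tilde\sigma$-mean zero on each $J$. The kernel of $S_A$ against $\tilde\sigma$ is $\sum_sH_s(\xi,y)/\varphi_A(y)$. Subtract from each term with $s\ge r_J$ its value at $y=z_J$. As $|\nabla\log\varphi_A|\le2/\delta\lesssim1/s$ on the support, this again gains $r_J/s$. So $|S_AF|\lesssim W_kf$, where $f$ is the conditional expectation of $|F|$ given the position. This proves \eqref{e:k1} for $\theta\le\theta_1/4$.

\subsection{The Estimate \eqref{e:k2}}

Let $\tau_A=\sum_{s>r}T_s1-p_A$. By \eqref{e:K} and \eqref{e:doubling}, the derivatives of $\tau_A$ of order $\kappa$ are bounded on $A$ by a constant times
\[
\sum_{s>r}s^{-d-\kappa}(s/r)^{2d+1}\sigma(A)\lesssim r^{-d-\kappa}\sigma(A).
\]
This is where $\kappa>d+1$ is needed. By Taylor's theorem,
\begin{equation}\label{e:taylor}
|\partial^a\tau_A|\lesssim r^{-d-|a|}\sigma(A)\quad\text{on }A,\qquad|a|\le\kappa.
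\end{equation}
We have
\[
\gamma_A=P_A\Bigl(\tau_A+\sum_{s\le r}u_s\Bigr),\qquad u_s(x)=\int K_s(x,y)(1-\chi_A(x,y))\,\sigma(dy).
\]
By \eqref{e:taylor} and \eqref{e:A2}, the contribution of $\tau_A$ to $\norm{\Pi_k\gamma_A}$ is $O(2^{-k}\sigma(A)^{1/2})$. By \eqref{e:chi},
\[
\varphi_A(x)^{1/2}\bigl(|u_s(x)|+s|\nabla u_s(x)|\bigr)\lesssim\frac sr\,s^{-d}\sigma(B(x,2s)).
\]
When $k\ge1$ and $s\ge2^{-k}r$, subtract $u_s(z_J)$ on each descendant $J$ of generation $k$. Then \eqref{e:schur} gives
\[
\norm{\Pi_kP_Au_s}\lesssim\frac sr\min\Bigl\{1,\frac{2^{-k}r}s\Bigr\}\sigma(5A)^{1/2}.
\]
The sum over $s\le r$ is $O((k+1)2^{-k}\tilde\sigma(A)^{1/2})$, which proves \eqref{e:k2}.

\subsection{The Estimate \eqref{e:k3}}

For a child $B$, the difference $p_B-p_A$ is the Taylor polynomial at $z_B$ of $\tau_A+\sum_{r_B<s\le r}T_s1$. By \eqref{e:K} and \eqref{e:taylor}, for every $x\in B$,
\[
|p_B-p_A|_B\lesssim\sum_{r_B<s\le r}\frac{r_B}s\,s^{-d}\sigma(B(x,4s)).
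\]
Square this, and use Cauchy--Schwarz with the weights $r_B/s$. Then multiply by $(r/r_B)^\theta$, integrate against $h_B\varphi_Bw$, and sum over $B$. The left side of \eqref{e:k3} is thus at most a constant times
\[
\sum_{s_0\le s\le r}(r/s)^\theta\int\Phi_s(x)\bigl(s^{-d}\sigma(B(x,4s))\bigr)^2\,w(dx).
\]
By \eqref{e:decay} we have $\Phi_s(x)\alpha(x,8s)\lesssim(s/r)^{\theta_0}$. So \eqref{e:schur} bounds the last display by $\sum_{s\le r}(s/r)^{\theta_0-\theta}\sigma(5A)\lesssim\tilde\sigma(A)$. All three estimates hold with $\theta=\theta_1/4$.\qed

\end{document}
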